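\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\begin{document}

\title[Degree spectra of linear orders]{Nonuniform permitting and the
  degree spectra of linear orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct a linear order which has an $X$-computable copy if and
  only if $X$ is not computable.  This answers a question of Downey.
  We strengthen the result in three ways: (i) The order is scattered,
  and one truth-table functional produces a copy of it from every
  noncomputable oracle.  (ii) There is a linear order whose spectrum is
  the class of nonlow degrees.  (iii) For every low$_2$ c.e.\ degree
  $\mathbf z$, the degrees not below $\mathbf z$ form the spectrum of a
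  linear order.  The proofs have a parallel in the nonuniform technique which Downey,
  Jockusch and Schupp developed for c.e.\ sets of density $1$.
\end{abstract}

\maketitle

\section{Introduction}

A countable structure can be presented on the natural numbers in many
ways, and its presentations may differ greatly in complexity.  Richter
\cite{R} studied when there is a presentation of least Turing degree.
She found that for general structures the least degree can be arbitrary,
while for a linear order it can only be $\mathbf 0$.  Since many linear
orders have no computable presentation, one is led to consider all the
presentations together.

\begin{defn}
  A \emph{copy} of a countably infinite structure $L$ is a structure
  with domain $\omega$ which is isomorphic to $L$.  The \emph{spectrum}
  of $L$ is the class of Turing degrees which compute a copy of $L$.
\end{defn}

By a theorem of Knight \cite{Kn}, the spectrum of an infinite linear
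order is also the class of the degrees of its copies.

Slaman \cite{Sl} and Wehner \cite{W} discovered that there are
structures whose spectrum consists of all degrees except $\mathbf 0$.
Their structures were designed for the purpose, and Downey asked whether
a linear order can have this spectrum (see \cite{D,Mi}).  A Boolean
algebra cannot, since every low Boolean algebra has a computable copy
\cite{DJ}.  Linear orders behave differently.  Jockusch and Soare
\cite{JS} showed that each nonzero c.e.\ degree contains a linear order
with no computable copy.  R.~Miller \cite{Mi} then found a single order
with no computable copy whose spectrum contains every nonzero
$\Delta^0_2$ degree, and this spectrum was later observed to contain
every hyperimmune degree (see \cite{F}).  As far as we know, this is the
strongest previous result on Downey's question.  We show that the answer
is yes.

\begin{thm}\label{main}
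  There is a scattered linear order $L$ whose spectrum is the class of
  nonzero degrees.  Moreover, there is a Turing functional $\Psi$, total
  on every oracle, such that $\Psi^X$ is a copy of $L$ if and only if
  $X$ is not computable.
\end{thm}

The blocks of our order are arranged in type $\omega$.  In this respect
it is as simple as possible, because an order with finitely many blocks
has a computable copy.

Frolov, Harizanov, Kalimullin, Kudinov and Miller \cite{F} proved that
the nonlow$_n$ degrees form the spectrum of a linear order for each
$n \geq 2$, leaving open the cases $n = 0$ and $n = 1$.  Theorem
\ref{main} is the first of these, and its proof also gives the second.

\begin{thm}\label{nonlow}
  There is a linear order whose spectrum is the class of nonlow degrees.
\end{thm}

One may also replace $\mathbf 0$ by another degree $\mathbf z$.
Kalimullin showed that $\{\mathbf x : \mathbf x \not\leq \mathbf z\}$ is
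the spectrum of some structure if $\mathbf z$ is low or c.e.; see
\cite{A} for these results and their limits.  For linear orders we
obtain the following.

\begin{thm}\label{cone}
  Let $Z$ be a low$_2$ c.e.\ set.  There are a scattered linear order
  $L$ and a Turing functional $\Psi$, total on every oracle, such that
  $L$ has no $Z$-computable copy and $\Psi^X$ is a copy of $L$ for every
  $X \not\leq_T Z$.
\end{thm}

The constructions in \cite{JS} and \cite{Mi} use permitting, so they
wait for an approximation to the oracle to change.  An arbitrary oracle
has no such approximation.  Our method instead resembles the nonuniform
technique of Downey, Jockusch and Schupp \cite[Theorem 4.3]{DJS}, who
built, below any nonlow c.e.\ set $C$, a c.e.\ set of density $1$ with no
computable subset of density $1$.  They attack a requirement $N_e$ once
for each bit of $C'$, and meet the disjunctions
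\[
  N_e \quad \text{or} \quad \lim_s g(e,i,s) = C'(i),
\]
where $g$ is a computable function built along the way.  An attack sets
out a large interval and waits for the opponent to cover it.  A failed
attack yields one correct bit, so the attacks cannot all fail, and the
construction need not know which of them succeed.

We too make one attack for each bit, using a large interval, and turn
each failure into a correct forecast of that bit.  The new point is that
an attack on a linear order can be made from either of two sides.  We
let the bit itself choose the side, and arrange that the choices do not
affect the final order type.  No approximation to the oracle is then
needed.  The idea that persistent failure should reveal the oracle is
also present in Wehner's proof \cite{W}.  From \cite{JS} and \cite{Mi} we
take the general form of the order: one interval for each opponent,
located by $\Pi^0_2$ guesses, in which we diagonalize by counting the
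points on either side of a chosen point.

Section \ref{schedules} contains the part of the construction which uses
the oracle.  The three theorems are proved in Sections \ref{noncomp},
\ref{jumps} and \ref{cones}.

\section{Terminology and notation}

Our notation for computability follows \cite{So}.  In particular,
$\Phi_e$ is the $e$th Turing functional, and we identify sets with their
characteristic functions.  A set $X$ is \emph{low$_n$} if
$X^{(n)} \leq_T \emptyset^{(n)}$, and \emph{low} means low$_1$.
Throughout, we put
\[ n(t) = 2^{t+1}. \]
A statement $(\forall k)(\exists y) R(k,y)$, with $R$ computable, is
\emph{confirmed up to $t$ at stage $s$} if
$(\forall k \leq t)(\exists y \leq s) R(k,y)$.

We write $\zeta$ and $\eta$ for the order types of the integers and the
rationals, and $A^*$ for the reverse of $A$.  The order $A \cdot B$ is
obtained by replacing each point of $B$ by a copy of $A$.  An order is
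\emph{scattered} if $\eta$ does not embed in it.  Two points are in the
same \emph{block} if only finitely many points lie between them.  The
\emph{predecessors} of a point are all the points to its left, and its
\emph{successors} are all the points to its right.

For $l, r \leq \omega$, let $T(l,r) = l + r^*$.  When we count points,
``at least $\omega$'' means infinitely many and ``fewer than $\omega$''
means finitely many.

\begin{obs}\label{omit}
  Every point of $T(l,r)$ has fewer than $l$ predecessors or fewer than
  $r$ successors.
\end{obs}

\section{Building an order from a schedule}\label{schedules}

We first describe the strategy in its simplest form.  Let $B$ be an
infinite computable order, and let $z$ be a point of $B$ with $l$
predecessors and $r$ successors.  By Observation \ref{omit},
$B \not\cong T(l,r)$, so we try to build $T(l,r)$.  We keep a left part,
a right part, and two spare points between them.  When a new point of
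$B$ appears to the left of $z$, our left spare point joins the left
part, and symmetrically for the right.  We then create a new spare point
beside the remaining one, on the side given by the next bit of $X$.  We
fail only if some point stays spare forever.  In that case, from some
time on, each new point of $B$ appears on the side just chosen by $X$,
and so $X$ is computable.

In the full construction we must guess which interval of the opponent's
order to watch.  Wrong guesses will add many points between two moves of
the right one, so we work with batches of points, each as large as
everything before it.  The next definition describes the instructions
which the builder receives.

\begin{defn}
  A \emph{run from $u$} consists of a set $E$ of stages $s > u$ and, for
  each $s \in E$, a triple $(a_s,b_s,i_s)$ of natural numbers with
  \[ u \leq a_s < s \quad \text{and} \quad u \leq b_s < s. \]
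  We say that the run \emph{acts} at $s \in E$ and \emph{announces} this
  triple.  The run is computable if $E$ and the triples are, and is
  infinite if $E$ is.  A \emph{schedule} is a run from $0$ which acts at
  every stage $s \geq 1$.

  For an infinite run we use the following terms.
  \begin{itemize}
  \item[(i)] Its \emph{limits} are $l = \liminf_{s \in E} n(a_s)$ and
    $r = \liminf_{s \in E} n(b_s)$.  Each is a positive even number or
    $\omega$.
  \item[(ii)] A stage $t \in E$ is a \emph{left stage} if $a_s \geq t$
    and $b_s \geq b_t$ for all $s > t$ in $E$.  It is a \emph{right
    stage} if $b_s \geq t$ and $a_s \geq a_t$ for all $s > t$ in $E$.
  \item[(iii)] A set $X$ \emph{succeeds at $t$} if $t$ is a left stage
    and $X(i_t) = 0$, or $t$ is a right stage and $X(i_t) = 1$.
  \end{itemize}
\end{defn}

The triple $(a_s,b_s,i_s)$ tells the builder to leave the first $n(a_s)$
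and the last $n(b_s)$ points undisturbed at stage $s$, and to consult
the bit $X(i_s)$.

\begin{lem}\label{build}
  From a schedule and a set $X$ one can uniformly compute a linear order
  $A^X$ on $\omega$ with the following property.  If the schedule has
  limits $l, r$ and $X$ succeeds at infinitely many stages, then
  $A^X \cong T(l,r)$.  In particular, $l$ and $r$ are then not both
  finite.
\end{lem}

\begin{proof}
  Stage $s \geq 1$ begins with an order $A_s$ on the numbers less than
  $n(s)$, where $A_1$ is the usual order.  To form $A_{s+1}$, insert the
  numbers in $[n(s), n(s+1))$, in their usual order, into a single gap
  of $A_s$.  If $X(i_s) = 1$, use the gap with exactly $n(a_s)$ points
  on its left.  If $X(i_s) = 0$, use the gap with exactly $n(b_s)$
  points on its right.  Since
  \[ n(a_s) + n(b_s) \leq 2n(s-1) = n(s), \]
  in both cases the gap has at least $n(a_s)$ points on its left and at
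  least $n(b_s)$ on its right.  Let $A^X = \bigcup_s A_s$.

  Let $U$ be the set of points of $A^X$ with fewer than $l$
  predecessors, and $V$ the set of points with fewer than $r$
  successors.  If $m \leq l$ is finite, then $n(a_s) \geq m$ for all
  large $s$.  So the first $m$ points of $A_s$ eventually stop changing
  and form an initial segment of $A^X$.  Hence $U$ is an initial segment
  of type $l$.  In the same way, $V$ is a final segment of type $r^*$.
  They are disjoint because $A^X$ is infinite.  It remains to show that
  every point lies in $U \cup V$.

  Suppose that $t$ is a left stage and $X(i_t) = 0$.  Let $F$ and $G$ be
  the parts of $A_t$ to the left and right of the gap used at stage $t$.
  Then $|F| \leq n(t)$ and $|G| = n(b_t)$.  At every later stage, the
  gap used has at least $n(t)$ points on its left and at least $n(b_t)$
  on its right.  By induction, $F$ remains an initial segment and $G$ a
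  final segment at all later stages, and hence in $A^X$.  Also
  $n(t) \leq l$ and $n(b_t) \leq r$, since $t$ is a left stage.
  Therefore $F \subseteq U$ and $G \subseteq V$, so every point of $A_t$
  is in $U \cup V$.  The same conclusion follows by symmetry if $t$ is a
  right stage and $X(i_t) = 1$.  Since $X$ succeeds at arbitrarily large
  $t$, we are done.
\end{proof}

The limits depend only on the schedule.  Thus all sets which succeed
infinitely often build the same order type, although they may place any
particular number quite differently.

Each guess about the opponent will give rise to runs of its own.  We now
combine them into one schedule by a priority argument.

\begin{lem}\label{merge}
  For $j, u \in \omega$ let $P(j,u)$ be a run from $u$, computable
  uniformly in $j$ and $u$.  Then one can uniformly compute a schedule
  for which one of the following holds.
  \begin{itemize}
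  \item[(i)] Every set succeeds at infinitely many stages, and for each
    $j$ there is $u \geq j$ such that $P(j,u)$ is finite.
  \item[(ii)] Some $P(j,u)$ is infinite and has the same limits as the
    schedule.  Each of its left (right) stages is a left (right) stage
    of the schedule, with the same triple.
  \end{itemize}
\end{lem}

\begin{proof}
  At stage $s \geq 1$, let $u_j(s)$ be the largest among $j$ and the
  stages before $s$ at which some $j' < j$ was selected.  \emph{Select}
  the least $j < s$ such that $P(j,u_j(s))$ acts at $s$, and announce
  its triple.  If there is no such $j$, announce $(s-1,s-1,0)$.  The
  resulting schedule has the following property:
  \begin{itemize}
  \item[$(*)$] If $j$ is selected at $t < s$, and no $j' \leq j$ is
    selected at any stage in $(t,s]$, then $a_s, b_s \geq t$.
  \end{itemize}
  Indeed, either $a_s = b_s = s-1$, or some $k > j$ is selected at $s$
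  and $a_s, b_s \geq u_k(s) \geq t$.

  Note also that if each $j' < j$ is selected only finitely often, then
  $u_j(s)$ has a final value $u \geq j$.  The stages after $u$ at which
  $j$ is selected are then exactly the stages at which $P(j,u)$ acts.

  {\bf Case 1}.  No $j$ is selected infinitely often.  The second
  assertion of (i) follows from the preceding remark.  We claim that
  there are arbitrarily large $t$ such that $a_s, b_s \geq t$ for all
  $s > t$.  If only finitely many selections are made, this holds for
  all large $t$.  Otherwise, given $t_0$, let $j$ be the least number
  selected after $t_0$, let $t$ be the last stage at which $j$ is
  selected, and apply $(*)$.  Since $a_t, b_t < t$, each such $t$ is
  both a left and a right stage, and every set succeeds at it.  So (i)
  holds.

  {\bf Case 2}.  Otherwise.  Let $j$ be the least number selected
  infinitely often, and let $u$ be the final value of $u_j(s)$.  The run
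  $P(j,u)$ acts at infinitely many stages $t_1 < t_2 < \cdots$, and the
  schedule agrees with it at these stages.  By $(*)$,
  \[ a_s, b_s \geq t_k \quad \text{whenever } t_k < s < t_{k+1}. \]
  These intermediate values tend to infinity, so they do not affect the
  limits.  Those occurring after $t_m$ are at least $t_m$, and hence
  exceed $a_{t_m}$ and $b_{t_m}$.  So if $t_m$ is a left or right stage
  of $P(j,u)$, it remains one in the schedule.  Thus (ii) holds.
\end{proof}

\section{The noncomputable degrees}\label{noncomp}

Call a linear order \emph{standard} if it has the form
\[
  L = \sum_{e \in \omega} \bigl( (2e+1) + \zeta + T(l_e,r_e) + \zeta \bigr),
\]
where each of $l_e, r_e$ is a positive even number or $\omega$, and they
are not both finite.  Such an order is scattered.  Its blocks are
\[ 2e+1, \quad \zeta, \quad l_e, \quad r_e^*, \quad \zeta \qquad (e \in \omega), \]
and they are arranged in type $\omega$.

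Fix a set $Z$, which will be empty in the proof of Theorem \ref{main}.
Let $B_e$ be the binary relation on $\omega$ computed by $\Phi_e^Z$, if
that function is total.  An \emph{$e$-guess} is a tuple
\[ (x_0, \dots, x_{2e},\ v,\ w,\ y_0, \dots, y_{2e+2}). \]
It is \emph{correct} if $B_e$ is defined and is a linear order on
$\omega$ in which:
\begin{itemize}
\item[(a)] the entries of the tuple are strictly increasing;
\item[(b)] the $x_i$ form a block, and the $y_i$ form a block;
\item[(c)] $v$ has no immediate predecessor and $w$ has no immediate
  successor;
\item[(d)] the interval $[v,w]$ is infinite.
\end{itemize}
We call $[v,w]$ the \emph{interval of the guess}.  Condition (b) says
that consecutive entries of each group are adjacent, that the first has
no immediate predecessor, and that the last has no immediate successor.
Thus correctness is $\Pi^0_2$ relative to $Z$, uniformly in $e$ and the
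guess.

\begin{lem}\label{guess}
  If $B_e$ is a copy of the standard order $L$ above, then there is
  exactly one correct $e$-guess, and its interval has type $T(l_e,r_e)$.
\end{lem}

\begin{proof}
  There is exactly one block of each odd finite size, so (a) and (b)
  determine the $x_i$ and the $y_i$.  Between them lies
  $\zeta + T(l_e,r_e) + \zeta$.  By (c), $v$ is the first point of
  $T(l_e,r_e)$, or else $r_e$ is finite and $v$ is the first point of
  $r_e^*$.  Likewise $w$ is the last point of $T(l_e,r_e)$, or else
  $l_e$ is finite and $w$ is the last point of $l_e$.  In either
  exceptional case $[v,w]$ is finite, contrary to (d).  So $v$ and $w$
  are the endpoints of $T(l_e,r_e)$, and this choice is correct.
\end{proof}

\begin{defn}
  A function $g : \omega \to \{0,1\}$ is a \emph{forecast} for an
  infinite run if, for each $i \geq 1$, the run has a stage $t$ with
  $i_t = i$ which is a left stage if $g(i) = 1$ and a right stage if
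  $g(i) = 0$.
\end{defn}

If $g$ is a forecast, then every set $X$ meets all of the following
requirements, for $i \geq 1$:
\[
  N_i : \quad X \text{ succeeds at some $t$ with } i_t = i,
  \quad \text{or} \quad g(i) = X(i).
\]
These resemble the disjunctions from \cite{DJS} displayed in the
introduction.  The next result reduces our theorems to the construction
of suitable runs.

\begin{prop}\label{assemble}
  Let $P_e(j,u)$ be a run from $u$, computable uniformly in $e$, $j$ and
  $u$.  Suppose that the following hold for each $e$.
  \begin{itemize}
  \item[(i)] Every infinite $P_e(j,u)$ has a $Z$-computable forecast.
  \item[(ii)] If $P_e(j,u)$ is infinite, with limits $l, r$, then there
    is a correct $e$-guess whose interval contains a point with at least
    $l$ predecessors and at least $r$ successors in that interval.
  \item[(iii)] If there is a correct $e$-guess, then there is $j$ such
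    that $P_e(j,u)$ is infinite for all $u \geq j$.
  \end{itemize}
  Then there are a standard order $L$ and a Turing functional $\Psi$,
  total on every oracle, such that $L$ has no $Z$-computable copy and
  $\Psi^X$ is a copy of $L$ for every $X \not\leq_T Z$.
\end{prop}

\begin{proof}
  For each $e$, merge the runs $P_e(j,u)$ by Lemma \ref{merge}.  Let
  $l_e, r_e$ be the limits of the resulting schedule, and let $A^X_e$ be
  the order built from it in Lemma \ref{build}.  Let $\Psi^X$ be the
  natural presentation on $\omega$ of
  \[ \sum_{e \in \omega} \bigl( (2e+1) + \zeta + A^X_e + \zeta \bigr). \]
  This is defined for every $X$, and is uniformly $X$-computable.

  Suppose $X \not\leq_T Z$.  We claim that $X$ succeeds infinitely often
  in the $e$th schedule.  This is immediate in case (i) of Lemma
  \ref{merge}.  In case (ii), let $g \leq_T Z$ be a forecast for the run
  given there.  Then $g(i) \neq X(i)$ for infinitely many $i$.  For each
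  such $i \geq 1$, the requirement $N_i$ gives a stage $t$ with
  $i_t = i$ at which $X$ succeeds in the run, and hence in the schedule.
  This proves the claim.  By Lemma \ref{build},
  $A^X_e \cong T(l_e,r_e)$, and $l_e, r_e$ are not both finite.  So
  $\Psi^X$ is a copy of the standard order $L$ with parameters
  $l_e, r_e$, and these do not depend on $X$.

  Suppose now that some $B_e$ is a copy of $L$.  By Lemma \ref{guess}
  there is a unique correct $e$-guess, and its interval has type
  $T(l_e,r_e)$.  Hypothesis (iii) rules out case (i) of Lemma
  \ref{merge}, so some infinite $P_e(j,u)$ has limits $l_e, r_e$.  By
  hypothesis (ii), the interval has a point with at least $l_e$
  predecessors and at least $r_e$ successors.  This contradicts
  Observation \ref{omit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  We apply Proposition \ref{assemble} with $Z = \emptyset$.  Fix $e$,
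  list the $e$-guesses effectively, and let $[v,w]$ be the interval of
  the $j$th guess.  Correctness of this guess is a $\Pi^0_2$ statement.
  We say that we \emph{see} $m$ points in an interval at stage $s$ if
  there are $m$ numbers less than $s$ whose membership in it is verified
  by $s$ steps of $\Phi_e^{\emptyset}$.

  The run $P_e(j,u)$ first waits for a stage $t_1 > u$ at which
  correctness is confirmed up to $u$ and, for some $z < t_1$, we see
  $n(u)$ points in $[v,z)$ and $n(u)$ points in $(z,w]$.  It fixes the
  least such $z$ and announces $(u,u,1)$.

  Suppose that it has announced $(a,b,k)$ at stage $t_k$.  It then waits
  for a stage $t_{k+1} > t_k$ at which correctness is confirmed up to
  $t_k$ and we see $n(t_k)$ points in $[v,z)$ or $n(t_k)$ points in
  $(z,w]$.  In the first case it announces $(t_k,b,k+1)$, and we put
  $g(k) = 1$.  Otherwise it announces $(a,t_k,k+1)$, and we put
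  $g(k) = 0$.  The run acts at no other stages.  Put $g(0) = 0$.

  Suppose that the run is infinite.  The first two coordinates of its
  announcements are nondecreasing.  Hence $t_k$ is a left stage if
  $g(k) = 1$ and a right stage if $g(k) = 0$.  So $g$ is a computable
  forecast, and (i) holds.  The guess is correct, since it is confirmed
  up to every $t_k$.  By induction, whenever $(a,b,k)$ is announced, $z$
  has at least $n(a)$ predecessors and at least $n(b)$ successors in
  $[v,w]$.  This gives (ii).

  Finally, if the $j$th guess is correct, then $[v,w]$ is infinite and
  every wait ends.  So $P_e(j,u)$ is infinite for every $u$, and (iii)
  holds.  The proposition now gives $L$ and $\Psi$.  If $X$ is
  computable, then so is $\Psi^X$, which therefore is not a copy of $L$.
\end{proof}

\section{The nonlow degrees}\label{jumps}

The proof of Theorem \ref{main} relativizes to any set $Y$.  The runs,
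schedules and forecasts become $Y$-computable, and the orders $A^X_e$
become $(X \oplus Y)$-computable.  We obtain an order $L_Y$ such that,
for all $X \geq_T Y$,
\begin{equation}\label{rel}
  X \text{ computes a copy of } L_Y \iff X \not\leq_T Y.
\end{equation}
We combine this with the following result, in its relativized form.

\begin{thm}[Downey and Knight \cite{DK}]\label{DK}
  Let $L$ be a countably infinite linear order and $X$ a set.  Then $X$
  computes a copy of $(\eta+2+\eta) \cdot L$ if and only if $X'$
  computes a copy of $L$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{nonlow}]
  Let $M = (\eta+2+\eta) \cdot L_{\emptyset'}$.  By Theorem \ref{DK},
  $X$ computes a copy of $M$ if and only if $X'$ computes a copy of
  $L_{\emptyset'}$.  Since $X' \geq_T \emptyset'$, it follows from
  \eqref{rel} that this happens if and only if
  $X' \not\leq_T \emptyset'$.
\end{proof}

In this proof a forecast is $\emptyset'$-computable and the builder
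consults $X'$.  By the Limit Lemma, the second alternative of $N_i$ thus
takes the form $\lim_s g(i,s) = X'(i)$, exactly as in \cite{DJS}.  Here,
however, $X$ need not be c.e.  Starting from $L_{\emptyset^{(m)}}$ and
applying Theorem \ref{DK} $m$ times gives the nonlow$_m$ degrees for
every $m$, which includes the cases treated in \cite{F}.

\section{Complements of lower cones}\label{cones}

We now prove Theorem \ref{cone}.  The opponent has the oracle $Z$, but
the runs must be computable, since the builder has only $X$.  A run will
therefore act on computations which may later be destroyed.  Each such
mistake adds points to our order and forces us to ask the opponent for a
larger count, and we must prevent this from happening forever at one
step.  We use the standard method of certifying computations by a
dominating function.

\begin{proof}[Proof of Theorem \ref{cone}]
  Let $\{Z_s\}$ be a computable enumeration of $Z$.  Since
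  $Z \leq_T \emptyset'$ and $Z'' \leq_T \emptyset''$, Martin's
  domination theorem \cite{Ma}, relativized to $Z$, gives a function
  $f \leq_T \emptyset'$ which dominates every total $Z$-computable
  function.  After increasing $f$, we may write $f(x) = \lim_s f(x,s)$,
  where $f(x,s)$ is computable and nondecreasing in $s$.

  Correctness of guesses is decidable from $Z''$, hence from
  $\emptyset''$, and so is $\Sigma^0_3$.  Thus there are uniformly
  $\Pi^0_2$ statements $Q(e,c,m)$ such that the $e$-guess $c$ is correct
  if and only if $Q(e,c,m)$ holds for some $m$.  Fix $e$, and list the
  pairs $(c,m)$ effectively so that each occurs infinitely often.  Let
  $(c,m)$ be the $j$th pair, let $[v,w]$ be the interval of $c$, and
  write $Q$ for $Q(e,c,m)$.  The run $P_e(j,u)$ will depend on $j$ only
  through $(c,m)$.

  We use two oracle searches, each carried out with $\Phi_e$.  The
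  search $S(N)$ looks for a point $z$ with $N$ points in $[v,z)$ and $N$
  points in $(z,w]$, and returns $z$.  The search $D(z,N)$ looks for $N$
  points in $[v,z)$ or $N$ points in $(z,w]$, and returns $1$ or $0$,
  respectively, according to which it finds first.  If $c$ is correct,
  then with oracle $Z$ both searches halt for all $N$ and all
  $z \in [v,w]$.

  The run keeps a finite list of \emph{claims} $C_0, \dots, C_{k-1}$,
  initially empty.  A claim records the answer to a search, the initial
  segment $\sigma$ of the oracle which was used, and a pair $(a,b)$.  It
  is \emph{true} if $\sigma \subset Z$, and is \emph{refuted} at $s$ if
  $\sigma \not\subset Z_s$.  As $Z$ is c.e., a true claim is never
  refuted after it is made, and a false claim is refuted at all large
  stages.

  \emph{Stage $s > u$.}  Let $t$ be the last stage at which the run
  acted, or $u$ if there is none.  Let the \emph{marker} $x$ be the
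  stage at which the last claim now on the list was made, or $u$ if the
  list is empty.  The \emph{current search} is $S(n(u))$ if the list is
  empty.  Otherwise it is $D(z,n(t))$, where $z$ is the answer in $C_0$.
  If $Q$ is not confirmed up to $t$ at stage $s$, do nothing.  If it is,
  carry out the first of the following steps which applies, if any.
  \begin{itemize}
  \item[(a)] If some claim is refuted, delete the first such claim and
    all later ones.
  \item[(b)] Suppose that for some $s_0$ with
    $t \leq s_0 \leq \min\{s, f(x,s)\}$, the current search halts in
    $s_0$ steps with oracle $Z_{s_0}$, using a string
    $\sigma \subset Z_s$.  (All such $s_0$ give the same computation.)
    Append a claim recording this computation.  If the list was empty,
    its pair is $(u,u)$.  Otherwise, let $(a,b)$ be the pair of the
    preceding claim.  The new pair is $(t,b)$ if the answer is $1$, and
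    $(a,t)$ if the answer is $0$.
  \end{itemize}
  The run acts at $s$ exactly when (a) or (b) is carried out.  It then
  announces the pair of the last claim on the new list, or $(u,u)$ if
  that list is empty, together with the length of the list.  This
  completes the description of the run.

  Along the list, the pairs are nondecreasing in both coordinates.  We
  also have:
  \begin{itemize}
  \item[$(\dagger)$] For each $x$, step (b) is carried out only finitely
    often with marker $x$.
  \end{itemize}
  This is because $t \leq f(x)$ on each such occasion, and $t$ increases
  whenever the run acts.  We now verify the hypotheses of Proposition
  \ref{assemble}.

  \emph{Hypotheses} (i) \emph{and} (ii).  Suppose that the run is
  infinite.  Then $Q$ holds, so $c$ is correct.  We show by induction
  that each position $k$ of the list eventually holds a permanent claim.
  Once the earlier positions do, $(\dagger)$ shows that only finitely
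  many more claims are put in position $k$.  If all were deleted, the
  list would eventually be constant and the run would stop acting, a
  contradiction.  Write $C_k$ for the permanent claim.  It is true,
  since a false claim is eventually deleted.  Conversely, a true claim
  preceded only by true claims is permanent.  So $Z$ computes the
  sequence $C_0, C_1, \dots$.

  Put $g(0) = 0$, and for $k \geq 1$ let $g(k)$ be the answer in $C_k$.
  Let $t$ be the last stage at which the run acted before making $C_k$.
  At $t$ it announced $(a,b,k)$, where $(a,b)$ is the pair of $C_{k-1}$.
  Every later announcement has a pair which is at least that of $C_k$ in
  both coordinates.  The pair of $C_k$ is $(t,b)$ if $g(k) = 1$ and
  $(a,t)$ if $g(k) = 0$, so $t$ is a left or a right stage accordingly.
  Thus $g$ is a $Z$-computable forecast, and (i) holds.

  It also follows that the limits of the run are the suprema of $n(a)$
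  and of $n(b)$ over the pairs $(a,b)$ of the permanent claims.  These
  claims are true.  By induction on $k$, if $C_k$ has pair $(a,b)$, then
  the point $z$ of $C_0$ has at least $n(a)$ predecessors and at least
  $n(b)$ successors in $[v,w]$.  This gives (ii).

  \emph{Hypothesis} (iii).  Suppose that $c$ is correct, and choose $m$
  so that $Q$ holds.  Call $x$ \emph{clean} for the run from $u$ if
  $x = u$, or if a claim is made at stage $x$ and all claims then on the
  list are true.  Cleanness is decidable from $Z$.  For clean $x$, let
  $h(u,x)$ be the first stage $s > x$ such that the list at the start of
  stage $s$ is the one from the end of stage $x$, and the current search
  halts in $s$ steps with oracle $Z_s$, using a string
  $\sigma \subset Z$.

  Such a stage exists.  If not, no true claim is ever appended directly
  to the list from stage $x$.  By $(\dagger)$, only finitely many false
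  ones are, and each is eventually deleted because $Q$ holds.  So the
  run eventually stops acting, with the list from stage $x$.  From then
  on the current search is fixed.  It halts with oracle $Z$, since $c$
  is correct and the claims on the list are true.  Every large $s$ then
  has the required property, a contradiction.

  Consequently
  \[ h(x) = \max\{h(u,x) : u \leq x \text{ and $x$ is clean for the run from $u$}\} \]
  is a total $Z$-computable function.  Choose $x_0$ such that
  $f(x) \geq h(x)$ for all $x \geq x_0$.  Let $u \geq x_0$, and let $x$
  be clean for the run from $u$, so that $x \geq x_0$.  From stage
  $h(u,x)$ until the run next acts, the current search is fixed, its
  computation is the true one, and (a) does not apply.  Since $Q$ holds
  and $f(x) \geq h(u,x)$, step (b) is eventually carried out and appends
  a true claim.  This produces a later clean stage.  Starting from
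  $x = u$, we see that the run from $u$ is infinite.

  Finally, choose $j \geq x_0$ such that $(c,m)$ is the $j$th pair.
  Then $P_e(j,u)$ is infinite for all $u \geq j$, so (iii) holds.  The
  theorem follows from Proposition \ref{assemble}.
\end{proof}

The proof uses the enumeration of $Z$ to ensure that a true claim is
never withdrawn, even temporarily.  We do not know whether Theorem
\ref{cone} holds for all low sets $Z$, or for all c.e.\ sets $Z$.

\end{document}
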